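\documentclass{article}
\usepackage{amssymb,amsmath,amsfonts,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{defn}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{exmp}[thm]{Example}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rem}{Remark}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ii}{\mathbf{i}}
\newcommand{\eps}{\varepsilon}
\newcommand{\so}{\mathfrak{so}}

\title{Dense Branching and Ergodicity in the Complex $N$-Body Problem with Arbitrary Masses and Charges}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $N\geq3$ bodies with positive masses move in the plane or in space under a force function $\sum k_{ij}/r_{ij}$ with arbitrary non-zero constants $k_{ij}$. Let $M$ be a complex level of the energy and the angular momentum. The solutions having a branch that escapes hyperbolically with a generic limit velocity fill a non-empty open set $\Omega\subset M$. We prove that the complex-time dynamics on $\Omega$ is ergodic, and that the values taken at any given time by the branches of any one of these solutions are dense in $\Omega$. The only exception is that of three bodies in space with zero angular momentum, whose motion is planar. Apart from this case, no level carries a non-constant meromorphic first integral. This covers classical atoms and molecules, and it settles the level of zero energy and zero angular momentum left open by Maciejewski, Przybylska and Combot. The proof uses the variational equation along a free motion.
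\end{abstract}

\section{Introduction}

This article studies the dynamics of the $N$-body problem in complex time. We consider $N\geq3$ bodies with masses $m_i>0$ in dimension $d=2$ or $3$, with force function $U=\sum_{i<j}k_{ij}/r_{ij}$ and $k_{ij}\neq0$. Gravitation corresponds to $k_{ij}=m_im_j$, and a system of charges $e_i$ to $k_{ij}=-e_ie_j$. Once the centre of mass, the energy $h$ and the angular momentum $c$ are fixed, does anything else confine a solution?

In celestial mechanics this question has been studied through first integrals. Bruns \cite{Br} excluded new algebraic integrals on the whole phase space (see \cite{JT}), and Poincar\'e \cite{Po} treated integrals depending analytically on a small mass. The theories of Ziglin and of Morales and Ramis \cite{Zi,Mo} gave the meromorphic non-integrability of the planar three-body problem \cite{Ts1,BW,MS} and the non-integrability of the planar $N$-body problem \cite{Co1}. Tsygvintsev \cite{Ts2} excluded even one additional meromorphic integral for three bodies in the plane, outside three families of masses. Three charged bodies are treated in \cite{PM}. A system without new global integrals may still have some on a special level. The best result that we know on this point is due to Maciejewski, Przybylska and Combot \cite{MPC}: the planar gravitational problem has no complete set of commuting rational integrals on any level $(h,c)\neq(0,0)$. Their theorem leaves open the level $(0,0)$, the spatial problem, general charges, and the existence of an incomplete set of integrals. Moreover, the absence of meromorphic integrals does not tell how large the closure of a trajectory is.

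In differential Galois theory, Aparicio-Monforte and Weil \cite{AW}, building on work of Kolchin and Kovacic, put the full variational equation into a \emph{reduced form}. An algebraic gauge transformation removes the coefficients that can be integrated, and those that remain generate the Lie algebra of the Galois group. Their treatment of Hill's problem shows that this can be decisive when the normal variational equation is trivial.

We meet a form of this kind along a \emph{free} motion, regarding the strength of the interaction as a variable (as is done with small parameters in \cite{Mo2,Ya}). No central configuration is needed, so the masses and charges are unrestricted. The Lie algebra that we find is abelian, and the Morales-Ramis criterion gives nothing. However, we show that this Lie algebra acts on the non-linear problem, by limits of analytic continuations. The reason is the logarithm in Chazy's expansion \cite{Ch} of an escaping solution: after many turns around $t=\infty$, the solution is almost free. The reduced form then moves the asymptotic positions, and the reduction matrix moves the asymptotic velocities. Together they reach every direction allowed by the classical integrals. This gives density of trajectories and ergodicity on an open subset of the level (Theorem \ref{main}), and the absence of meromorphic integrals on the whole level (Corollary \ref{integrals}).

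Other ingredients also have a history. Analytic coordinates at infinity and real scattering near infinity were studied by Duignan, Moeckel, Montgomery and Yu \cite{DMMY}. Deducing density and ergodicity from flows in the closure of a holonomy pseudogroup is a standard method for generic holomorphic foliations \cite{Il,Na,LR}. The link between branching and non-integrability is developed in \cite{Ko,Zi}, and the notion of dense branching is Kruskal's \cite{KC}.

Section 2 collects background material. Section 3 computes the reduced form and the scattering maps that it governs. Section 4 proves the main theorem, and Section 5 applies it to integrability. Three algebraic lemmas are proved in the Appendix.

\section{Background material}

The facts in this section are essentially known. We prove them in the form that we need.

\subsection{The complex $N$-body problem}

We write $x\cdot y$ for the standard bilinear form on $\C^d$, and $x^2=x\cdot x$. Put
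$$E=\Big\{q\in(\C^d)^N:\ \sum m_iq_i=0\Big\},$$
$$\langle q,p\rangle=\sum m_i\,q_i\cdot p_i,\qquad q\wedge p=\sum m_i\,q_i\wedge p_i .$$
The letters $\alpha,\gamma$ denote pairs $(i,j)$ with $i<j$, and $q_\alpha=q_i-q_j$. Define $\iota_\alpha:\C^d\to E$ by $\langle\iota_\alpha x,q\rangle=x\cdot q_\alpha$. Then $(\iota_\gamma x)_\alpha=\mu_{\alpha\gamma}x$, where $\mu_{\alpha\alpha}=1/m_i+1/m_j$, where $\mu_{\alpha\gamma}=\pm1/m_l$ if the pairs share exactly one body $l$ (we call them \emph{adjacent}), and where $\mu_{\alpha\gamma}=0$ otherwise.

As in \cite{Co2,MPC}, the distances are added to the coordinates:
$$Q=\{(q,r):\ q\in E,\quad r_\alpha^2=q_\alpha^2\neq0\ \text{ for all }\alpha\}.$$
This is an unramified covering of an open subset of $E$. A \emph{sign vector} $\sigma=(\sigma_\alpha)$, $\sigma_\alpha=\pm1$, acts on it by $r_\alpha\mapsto\sigma_\alpha r_\alpha$. Scalars act on both $q$ and $r$. On $Q$ we have
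$$U=\sum_\alpha\frac{k_\alpha}{r_\alpha},\qquad \nabla U=\sum_\alpha g_\alpha,\qquad g_\alpha=-\frac{k_\alpha}{r_\alpha^3}\,\iota_\alpha q_\alpha ,$$
with $k_\alpha\in\C\setminus\{0\}$. The $N$-body problem is the case $\eps=1$ of
\begin{equation}\label{newton}
q'=p,\qquad p'=\eps\nabla U(q,r)
\end{equation}
on $Q\times E$. The functions $H=\frac12\langle p,p\rangle-\eps U$ and $L=q\wedge p$ are first integrals. Unless $\eps$ is mentioned, it equals $1$. We fix $h\in\C$ and $c\in\bigwedge^2\C^d$, and we assume throughout that
\begin{equation}\label{hyp}
c\neq0\quad\text{if}\quad N=d=3 .
\end{equation}
The \emph{level} $M$ is the set of regular points of $(H,L)$ at which $(H,L)=(h,c)$. The \emph{branches} of a local solution are its analytic continuations, with values in $Q\times E$, along paths in the $t$-plane. Its \emph{graph} is the union of the graphs of all its branches.

\subsection{Hyperbolic solutions}

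Let $w=(v,\rho)\in Q$ and $a\in E$. A solution of (\ref{newton}) has \emph{data} $(w,a)$ if, as $t\to+\infty$,
\begin{equation}\label{data}
(q,r)/t\to w,\qquad p\to v,\qquad q-tp+\eps\nabla U(w)\log t\to a .
\end{equation}

\begin{lem}[compare \cite{Ch,DMMY}]\label{chazy}
For every $(w,a,\eps)$ there is a unique solution with data $(w,a)$. Locally uniformly in $(w,a,\eps)$, it is defined on a sector $|t|>t_*$, $|\arg t|<3\pi$, and satisfies (\ref{data}) as $t\to\infty$ in this sector. Moreover:
\begin{enumerate}
\item It is holomorphic in $(w,a,\eps)$. For fixed $t$ and $\eps$, the map $(w,a)\mapsto(q,r,p)(t)$ is a local biholomorphism. We have $H=\frac12\langle v,v\rangle$ and $L=a\wedge v$.
\item Its branch $q(e^{2\pi\ii}t)$ has data $(w,a-2\pi\ii\eps\nabla U(w))$.
\item If $\eps=1/\lambda$ with $0<\arg\lambda<\pi$, then $\lambda q(t/\lambda)$ solves the problem with $\eps=1$ and has data $(w,\lambda a+\nabla U(w)\log\lambda)$.
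\end{enumerate}
\end{lem}

\begin{proof}
Lift $p$ to the point of $Q$ near $w$. Put $s=1/t$, $z=q-tp$ and $y=z-\eps\nabla U(p)\log s$. By homogeneity, (\ref{newton}) becomes
\begin{align*}
\frac{dp}{ds}&=-\eps\nabla U(p+sz),\\
\frac{dy}{ds}&=\eps\,\frac{\nabla U(p+sz)-\nabla U(p)}{s}+\eps^2\log s\;\nabla^2U(p)\,\nabla U(p+sz).
\end{align*}
Conditions (\ref{data}) imply $p-v=O(s)$, and they are equivalent to $(p,y)\to(v,a)$. Near $(v,a)$, the right-hand sides and their derivatives in $(p,y)$ are $O(|\log s|)$, which is integrable at $0$. Picard iteration, with integrals along rays from $0$, therefore converges uniformly on a small sector. This gives existence and holomorphic dependence, and Gronwall's lemma gives uniqueness along each ray. The linearized equation has integrable coefficients, so $(v,a)\mapsto(p,y)(s)$ has an invertible differential. The values of $H$ and $L$ follow by taking limits, since $q\wedge p=y\wedge p$. Assertions 2 and 3 follow by substitution in (\ref{data}).
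\end{proof}

\subsection{Limits of local maps}

Let $\mathcal F$ be a family consisting of closed subsets $Z$ of a complex manifold and of bounded measurable functions $f$ on it. A \emph{symmetry} of $\mathcal F$ is a local biholomorphism $\varphi$, from an open subset $O$ into the manifold, such that $\varphi^{-1}(Z)=Z\cap O$ and $f\circ\varphi=f$ almost everywhere on $O$, for all $Z,f\in\mathcal F$. This is a local property. It is preserved by composition and by local inversion. A germ of holomorphic vector field is an \emph{infinitesimal symmetry} if its flow for small complex times consists of symmetries.

\begin{lem}\label{limits}
\begin{enumerate}
\item A local biholomorphism which is a locally uniform limit of symmetries is a symmetry.
\item Let $j\geq1$. Suppose that in a chart there are symmetries $\mathrm{Id}+\lambda^{-j}X+o(|\lambda|^{-j})$, uniformly as $\lambda\to\infty$ in the upper half-plane. Then $X$ is an infinitesimal symmetry. The infinitesimal symmetries at a point form a vector space.
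\item Suppose that some infinitesimal symmetries are tangent to the fibres of a submersion and span the tangent space to the fibre at a point. Then, on a fixed neighbourhood of this point, every $Z$ and (almost everywhere) every $f$ is a pull-back by the submersion.
\end{enumerate}
\end{lem}

\begin{proof}
1. Let $\varphi_n\to\varphi$. On small balls and for large $n$, the $\varphi_n$ are injective, their Jacobians are bounded away from zero, and their inverses converge to $\varphi^{-1}$. As $Z$ is closed, both $\varphi$ and $\varphi^{-1}$ send points of $Z$ to $Z$. Approximating $f$ in $L^1$ by continuous functions shows that $f\circ\varphi_n\to f\circ\varphi$ in $L^1_{\rm loc}$.

2. If $\psi_n=\mathrm{Id}+\eps_nX_1+o(\eps_n)$ with $\eps_n\downarrow0$, the iterates $\psi_n^{\lfloor s/\eps_n\rfloor}$ converge to $\exp(sX_1)$ for small $s\geq0$, by the convergence of Euler's method. Taking $\lambda$ on two rays, we apply this to $X_1=\omega X$ for two $\R$-independent numbers $\omega$, and conclude by 1. For sums, use $\exp(X_1/\lambda)\circ\exp(X_2/\lambda)$.

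3. Compositions of the flows sweep out the local fibres, and the distributional derivatives of $f$ along these fibres vanish.
\end{proof}

\section{A reduced form along a free motion}

\subsection{Generic limit velocities}

We write $\tau$ for the time when $\eps$ is small. For $\eps=0$, the solution with data $(w,b)$ is the line $v\tau+b$. Decompose
$$b_\alpha=\theta_\alpha v_\alpha+\beta_\alpha,\qquad\theta_\alpha\in\C,\quad\beta_\alpha\cdot v_\alpha=0 .$$
The distances $R_\alpha(\tau)$ along the line satisfy
$$R_\alpha^2=\rho_\alpha^2(\tau+\theta_\alpha)^2+\beta_\alpha^2,\qquad R_\alpha\sim\rho_\alpha\tau\quad(\tau\to\infty).$$
Let $\Pi(v)\subset\C^d$ be the span of $v_1,\dots,v_N$, and let $Q_h=\{w\in Q:\langle v,v\rangle=2h\}$.

\begin{defn}\label{generic}
The set $V$ of \emph{generic limit velocities} consists of the $w\in Q_h$ such that:
\begin{enumerate}
\item[(a)] $\dim\Pi(v)=\min(d,N-1)$, and $v_\alpha^2v_\gamma^2\neq(v_\alpha\cdot v_\gamma)^2$ for adjacent $\alpha,\gamma$;
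\item[(b)] for every sign vector $\sigma$ and $b=\nabla U(\sigma w)$, the numbers $\beta_\alpha^2$ are non-zero and the numbers $\theta_\alpha$ are pairwise distinct;
\item[(c)] $c\notin\bigwedge^2\Pi(v)$ if $N=d=3$.
\end{enumerate}
\end{defn}

The set $V$ is invariant under sign vectors. For $w\in V$ we have $\Pi(v)=\C^d$, except when $N=d=3$, in which case $\Pi(v)$ is a non-degenerate plane. The next two lemmas are proved in the Appendix.

\begin{lem}\label{Vconnected}
The manifolds $Q$ and $Q_h$ are connected, and $V$ is the complement of a proper analytic subset of $Q_h$. In particular $V$ is non-empty and connected.
\end{lem}

\begin{lem}\label{span}
Let $w\in V$ and $W(w)=\{b\in E:b\wedge v=0\}$.
\begin{enumerate}
\item The map $a\mapsto a\wedge v$ is onto, and its kernel $W(w)$ is spanned by the $g_\alpha(w)$.
\item The vectors $\iota_\alpha\beta_\alpha$, for all $\alpha$ and all $b\in W(w)$, span
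$$\{u\in E:\ \langle u,v\rangle=0,\ \ u_i\in\Pi(v)\text{ for all }i\}.$$
\end{enumerate}
\end{lem}

Take $w\in V$ and $b=\nabla U(w)$. Choose a base point $\tau_0>0$ larger than the moduli of all zeros of the $R_\alpha^2$. Continuation along a loop $\Gamma$ avoiding these zeros multiplies each $R_\alpha$ by a sign $\sigma_\alpha$. We call $\sigma$ the \emph{sign of} $\Gamma$. These signs form a group $\Sigma=\Sigma(w)$, whose order divides $n_0=2^{N(N-1)/2}$.

By (b), each $R_\alpha^2$ has two simple zeros, and two of these polynomials never have the same pair of zeros. The characters $\sigma\mapsto\sigma_\alpha$ of $\Sigma$ are therefore non-trivial and pairwise distinct:
\begin{equation}\label{characters}
\sum_{\sigma\in\Sigma}\sigma_\alpha=0,\qquad\sum_{\sigma\in\Sigma}\sigma_\alpha\sigma_\gamma=0\quad(\alpha\neq\gamma).
\end{equation}
For each $\sigma\in\Sigma$ choose a loop $\Gamma_\sigma$ of sign $\sigma$. Let $\widehat\Gamma_\sigma$ follow $\Gamma_\sigma$, then the circle $|\tau|=\tau_0$ clockwise, then $\Gamma_\sigma$ backwards. Its sign is trivial, and
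\begin{equation}\label{periods}
\int_{\widehat\Gamma_\sigma}\frac{\rho_\alpha\,d\tau}{R_\alpha}=-2\pi\ii\,\sigma_\alpha .
\end{equation}
Finally, put $F_\sigma(w)=\nabla U(\sigma w)=\sum\sigma_\alpha g_\alpha(w)$ and $D_\sigma=F_\sigma-\nabla U$. By (\ref{characters}),
\begin{equation}\label{inversion}
\sum_{\sigma\in\Sigma}\sigma_\alpha F_\sigma=\sum_{\sigma\in\Sigma}\sigma_\alpha D_\sigma=|\Sigma|\,g_\alpha .
\end{equation}

\subsection{Reduction of the variational equation}

Recall from \cite{AW} that a linear system over a differential field $K$ is in \emph{reduced form} if its matrix lies in $\mathfrak g(\overline K)$, where $\mathfrak g$ is the Lie algebra of its differential Galois group.

Add the equation $\eps'=0$ to (\ref{newton}) and use the variables $p$, $z=q-\tau p$ and $\eps$. Along the line $v\tau+b$, the variational equation has coefficients in $K=\C(\tau,(R_\alpha)_\alpha)$ and reads
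\begin{equation}\label{VE}
p_1'=\eps_1\nabla U(v\tau+b),\qquad z_1'=-\eps_1\tau\,\nabla U(v\tau+b),\qquad\eps_1'=0 .
\end{equation}
Its diagonal blocks vanish, so all the information is in the last column.

\begin{prop}\label{reduction}
Assume that all $\beta_\alpha^2\neq0$. Put
$$A_\alpha=\frac{k_\alpha}{R_\alpha}\,\iota_\alpha\Big(\frac{v_\alpha}{\rho_\alpha^2}-\frac{(\tau+\theta_\alpha)\beta_\alpha}{\beta_\alpha^2}\Big),\qquad
B_\alpha=\theta_\alpha A_\alpha-\frac{k_\alpha\,\iota_\alpha(v_\alpha\tau+b_\alpha)}{\rho_\alpha^2R_\alpha}.$$
The gauge transformation $\eta=p_1-\eps_1\sum A_\alpha$, $\zeta=z_1-\eps_1\sum B_\alpha$ takes (\ref{VE}) to
\begin{equation}\label{reduced}
\eta'=0,\qquad\zeta'=-\eps_1\sum_\alpha\frac{\rho_\alpha}{R_\alpha}\,g_\alpha(w),\qquad\eps_1'=0 .
\end{equation}
If $w\in V$ and $b=\nabla U(w)$, this is a reduced form, and $\mathfrak g$ is the abelian algebra of the maps $(\eta,\zeta,\eps_1)\mapsto(0,\eps_1u,0)$ with $u\in W(w)$.
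\end{prop}

\begin{proof}
Drop the index $\alpha$ and put $x=\tau+\theta$. The force of the pair along the line is $-k\iota(vx+\beta)/R^3$. We have
$$\Big(\frac1{\rho^2R}\Big)'=-\frac{x}{R^3},\qquad\Big(\frac{x}{\beta^2R}\Big)'=\frac1{R^3},\qquad
\Big(\frac{vx+\beta}{\rho^2R}\Big)'=\frac{v}{\rho^2R}-\frac{x(vx+\beta)}{R^3}.$$
The first two identities show that $A'$ is this force. The third gives $-\tau A'=B'+k\iota v/(\rho^2R)$. This proves (\ref{reduced}).

The Galois group of (\ref{reduced}) consists of maps $\zeta\mapsto\zeta+\eps_1u$ with $u$ in the span $W(w)$ of the $g_\alpha(w)$. It contains the monodromy along $\widehat\Gamma_\sigma$, for which $u=2\pi\ii F_\sigma(w)$. These vectors span $W(w)$ by (\ref{inversion}), and an algebraic subgroup of a complex vector space is a subspace.
\end{proof}

\subsection{Scattering maps}

Fix $w_0\in V$, $b_0=\nabla U(w_0)$ and a loop $\Gamma$ of sign $\sigma$. We take $\tau_0$ large enough for Lemma \ref{chazy} to apply near $(w_0,b_0,0)$ and its images under all sign vectors.

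\begin{lem}\label{scattering}
For $(w,b,\eps)$ near $(w_0,b_0,0)$, the solution of (\ref{newton}) with data $(w,b)$ continues along $\Gamma$ to a solution with data $(w^*,b^*)$. These are holomorphic in $(w,b,\eps)$ and equal $(\sigma w,b)$ for $\eps=0$. Write
$$v^*=v+\eps\Delta(w,b)+O(\eps^2),\qquad b^*=b+\eps\Theta(w,b)+O(\eps^2).$$
Then
\begin{equation}\label{deflection}
\Delta=\sum_\alpha(1-\sigma_\alpha)\delta_\alpha,\qquad\delta_\alpha=\frac{k_\alpha}{\rho_\alpha\beta_\alpha^2}\,\iota_\alpha\beta_\alpha .
\end{equation}
If $\sigma$ is trivial, then $\Delta=0$ and $\Theta=-\sum_\alpha g_\alpha(w)\int_\Gamma\rho_\alpha\,d\tau/R_\alpha$.
\end{lem}

\begin{proof}
Compose the map of Lemma \ref{chazy}(1) at time $\tau_0$, the flow along $\Gamma$, and the inverse of the same map near $(\sigma w_0,b_0)$. This gives $(w^*,b^*)$.

The derivative of the solution in $\eps$ at $\eps=0$ solves (\ref{VE}) with $\eps_1=1$. The limits (\ref{data}) are uniform in $\eps$, so they may be differentiated. On the initial branch, $p_1\to0$ and $z_1+\nabla U(w)\log\tau\to0$. On the final branch, $p_1\to\Delta$ and $z_1+\nabla U(\sigma w)\log\tau\to\Theta$. Now $\eta$ is constant, while $A_\alpha$ tends to $-\delta_\alpha$ on the initial branch and to $-\sigma_\alpha\delta_\alpha$ on the final one. This gives (\ref{deflection}). If $\sigma$ is trivial, the $B_\alpha$ return to themselves, and $\Theta$ is the increment of $\zeta$ along $\Gamma$.
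\end{proof}

We now return to $\eps=1$. Let $\lambda$ be large, with $0<\arg\lambda<\pi$. For $w$ near $w_0$ and $a/\lambda$ near $b_0$, apply Lemma \ref{scattering} with
\begin{equation}\label{rescale}
\eps=1/\lambda,\qquad b=(a-\nabla U(w)\log\lambda)/\lambda ,
\end{equation}
and put $S_\lambda(w,a)=(w^*,a^*)$, where $a^*=\lambda b^*+\nabla U(w^*)\log\lambda$. This is a local biholomorphism. By Lemma \ref{chazy}(3), $(w,a)$ and $S_\lambda(w,a)$ are the data of two branches of one solution of the $N$-body problem. Uniformly in $(w,b)$,
\begin{equation}\label{S}
\begin{aligned}
v^*&=v+\lambda^{-1}\Delta(w,b)+O(|\lambda|^{-2}),\\
a^*&=a+D_\sigma(w)\log\lambda+\Theta(w,b)+O(|\lambda^{-1}\log\lambda|).
\end{aligned}
\end{equation}

\section{Reduced form and ergodicity}

The data of solutions on the level $M$ with a generic limit velocity form the manifold
$$Y=\{(w,a)\in V\times E:\ a\wedge v=c\}.$$
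By Lemma \ref{span}, the projection $\pi:Y\to V$ is an affine bundle whose fibres are parallel to $W(w)$. Two points of $Y$ are \emph{equivalent} if they are the data of two branches of one solution.

Let $\mathcal F$ consist of all closed subsets of $Y$ that are unions of classes, and of all bounded measurable functions that are constant on classes. The maps $S_\lambda$ preserve $H$ and $L$, so they restrict to symmetries of $\mathcal F$. For a holomorphic section $u(w)\in W(w)$, we write
$$T[u](w,a)=(w,a+u(w)).$$
By Lemma \ref{chazy}(2), $T[2\pi\ii\nabla U]$ is a symmetry.

\subsection{The Galois group acts by symmetries}

Let $G$ be the set of $\kappa\in\C$ such that $T[\kappa g_\alpha]$ is a symmetry for every $\alpha$. By Lemma \ref{limits}(1), it is a closed subgroup of $\C$. In the next two proofs we fix $w_0\in V$ and $\Sigma=\Sigma(w_0)$. All limits are uniform for $w$ near $w_0$ and $a$ in a compact set.

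\begin{lem}\label{lattice}
The number $2\pi\ii n_0$ belongs to $G$.
\end{lem}

\begin{proof}
Let $\sigma\in\Sigma$, and let $S_\lambda$ be attached to the loop $\widehat\Gamma_\sigma$, whose sign is trivial. For $\lambda=2\pi\ii n$ with $n$ a large integer, consider the symmetry
$$T[-\lambda\nabla U]\circ S_\lambda\circ T[\lambda\nabla U].$$
Here $\Delta=0$, so $w^*-w=O(n^{-2})$ and $\lambda(\nabla U(w)-\nabla U(w^*))\to0$. Also $\Theta=2\pi\ii F_\sigma(w)$ by (\ref{periods}). Hence (\ref{S}) shows that these symmetries converge to $T[2\pi\ii F_\sigma]$. By (\ref{inversion}), $T[2\pi\ii|\Sigma|g_\alpha]$ is a symmetry over a neighbourhood of $w_0$. Finally, $|\Sigma|$ divides $n_0$ and $w_0$ is arbitrary.
\end{proof}

To pass from these periods to the whole Galois group, we compare scattering maps at two different scales.

\begin{prop}\label{galois}
We have $G=\C$.
\end{prop}

\begin{proof}
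Let $\sigma\in\Sigma$, and let $S_\lambda$ now be attached to $\Gamma_\sigma$. Put
$$\Phi_\lambda=T[-\lambda F_\sigma]\circ S_\lambda\circ T[\lambda\nabla U],\qquad
\widetilde\Phi_\lambda=T[D_\sigma\log\lambda]\circ\Phi_\lambda .$$
If $\lambda\in G$, then $\Phi_\lambda$ is a symmetry. As $\lambda\to\infty$, the vector $b$ of (\ref{rescale}) tends to $\nabla U(w)$. Since $\sigma w^*$ is near $w$, the first line of (\ref{S}) gives
$$\lambda\big(F_\sigma(w^*)-\nabla U(w)\big)\to\nabla^2U(w)\,\Delta,\qquad D_\sigma(w^*)=-D_\sigma(w)+O(1/\lambda).$$
The logarithmic terms in $\widetilde\Phi_\lambda$ therefore cancel, and $\widetilde\Phi_\lambda$ converges to the biholomorphism
$$\Phi(w,a)=\big(\sigma w,\ a+\Theta-\nabla^2U(w)\,\Delta\big),$$
where $\Delta$ and $\Theta$ are evaluated at $(w,\nabla U(w))$. This limit does not depend on how $\lambda$ tends to $\infty$ in the upper half-plane.

Let $\kappa_1,\kappa_2\in G$ have positive imaginary parts, and put $\ell=\log\kappa_2-\log\kappa_1$. With suitable local inverses, the maps
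$$\Phi_{n\kappa_2}^{-1}\circ\Phi_{n\kappa_1}=\widetilde\Phi_{n\kappa_2}^{-1}\circ T[\ell D_\sigma]\circ\widetilde\Phi_{n\kappa_1}$$
are symmetries. They converge to $\Phi^{-1}\circ T[\ell D_\sigma]\circ\Phi=T[-\ell D_\sigma]$. By (\ref{inversion}), and since $w_0$ is arbitrary, we obtain
$$n_0(\log\kappa_2-\log\kappa_1)\in G .$$
First take for $\kappa_1,\kappa_2$ positive integer multiples of $2\pi\ii n_0$. Then $G$ contains $n_0\log\mathbb Q_{>0}$, hence $\R$. Next take $\kappa_1=2\pi\ii n_0$ and $\kappa_2\in\kappa_1+\R$. The imaginary part of $\ell$ then fills an interval, so $G=\C$.
\end{proof}

\subsection{The reduction matrix moves the velocities}

By Proposition \ref{galois} and Lemmas \ref{span}(1) and \ref{limits}(3), the members of $\mathcal F$ have the form $Z=\pi^{-1}(Z_0)$ and $f=f_0\circ\pi$ almost everywhere. Let $\mathcal F_0$ be the family of these closed sets $Z_0$ and functions $f_0$ on $V$.

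\begin{prop}\label{velocities}
Every $Z_0$ is empty or equal to $V$, and every $f_0$ is constant almost everywhere.
\end{prop}

\begin{proof}
As $V$ is connected, Lemma \ref{limits}(3) reduces the claim to the following one: the infinitesimal symmetries of $\mathcal F_0$ span the tangent space $\{u:\langle u,v_0\rangle=0\}$ at each $w_0\in V$.

\smallskip\noindent\emph{First order.}
Take a holomorphic section $a_0(w)$ of $\pi$ near $w_0$, and put $b(w)=\sum\kappa_\gamma g_\gamma(w)$ with constants $\kappa_\gamma$ close to $1$. For $\sigma\in\Sigma(w_0)$ and the loop $\Gamma_\sigma$, define
$$\psi_\lambda(w)=\pi\circ S_\lambda\big(w,\ a_0(w)+\lambda b(w)\big).$$
As $\lambda\to\infty$ this map tends to $\sigma$, so it is a local biholomorphism for large $\lambda$. It preserves the sets $Z_0$ because $S_\lambda$ preserves the sets $Z$. For fixed $\lambda$, the map $(w,(\kappa_\gamma))\mapsto(w,a_0(w)+\lambda b(w))$ is a submersion into $Y$. By Fubini's theorem, $f_0\circ\psi_\lambda=f_0$ almost everywhere for almost all $(\kappa_\gamma)$. Lemma \ref{limits}(1), applied to the single function $f_0$, extends this to all $(\kappa_\gamma)$.

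Thus $\psi_\lambda$ is a symmetry of $\mathcal F_0$. So are its limit $\sigma$ and
$$\varphi_\lambda=\sigma^{-1}\circ\psi_\lambda=\mathrm{Id}+\lambda^{-1}\sum_\alpha(1-\sigma_\alpha)\,\delta_\alpha(w,b(w))+o(1/\lambda).$$
By Lemma \ref{limits}(2), the sum is an infinitesimal symmetry. By (\ref{characters}), each $\delta_\alpha(w,b(w))$ is a linear combination of these sums, so it is one too.

The vector $b(w_0)$ ranges over an open subset of $W(w_0)$, and $\beta_\alpha$ is linear in $b$. The values of our fields at $w_0$ therefore span the space of Lemma \ref{span}(2). This is the whole tangent space unless $N=d=3$.

\smallskip\noindent\emph{Second order, for $N=d=3$.}
For $u\in E$, let $u^\perp$ be obtained by projecting each $u_i$ orthogonally onto the normal of the plane $\Pi(v)$. The two-dimensional space $E^\perp$ of these vectors is tangent to $V$, and $d\Pi$ maps it isomorphically onto the tangent space of the Grassmannian of planes. So $\Pi$ is a submersion on $V$. The fields found above are tangent to its fibres and span them.

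Choose local coordinates $(\Pi,x)$ on $V$. By Lemma \ref{limits}(3), the members of $\mathcal F_0$ depend only on $\Pi$ near $w_0$. Hence
$$\widehat\varphi_\lambda:\ w\mapsto\big(\Pi(\varphi_\lambda(w)),\ x(w)\big)$$
is also a symmetry for large $\lambda$. We compute its leading term.

The reflection in $\Pi(v)$ fixes $w$ and commutes with the map of Lemma \ref{scattering}. Therefore the holomorphic function $(v^*-v-\eps\Delta)^\perp$ vanishes when $b^\perp=0$, and so it is $O(|\eps|^2|b^\perp|)$. The vectors $g_\gamma(w)$ have no normal component, so in (\ref{rescale}) we have $b^\perp=a_0^\perp/\lambda$. Since $\beta_\alpha^\perp=b_\alpha^\perp$, formula (\ref{deflection}) gives
$$(v^*)^\perp=\lambda^{-2}\sum_\alpha(1-\sigma_\alpha)X_\alpha+o(\lambda^{-2}),\qquad
X_\alpha=\frac{k_\alpha}{\rho_\alpha\beta_\alpha^2}\,\iota_\alpha(a_0^\perp)_\alpha ,$$
with $\beta_\alpha$ evaluated at $b(w)$. As $\Pi(v^*-(v^*)^\perp)=\Pi(v)$, we get
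$$\widehat\varphi_\lambda=\mathrm{Id}+\lambda^{-2}\sum_\alpha(1-\sigma_\alpha)\big(d\Pi(X_\alpha),0\big)+o(\lambda^{-2}).$$
As before, each $(d\Pi(X_\alpha),0)$ is an infinitesimal symmetry. Condition (c) of Definition \ref{generic} and $a_0\wedge v=c$ imply $a_0^\perp\neq0$. Hence at least two of the three differences $(a_0^\perp)_\alpha$ are non-zero. The corresponding $X_\alpha$ span $E^\perp$, which supplies the missing directions.
\end{proof}

\subsection{Density and ergodicity}

Let $\Omega$ be the set of all values of all branches of the solutions with data in $Y$. Null sets are understood with respect to Lebesgue measure in charts. Our main result is the following.

\begin{thm}\label{main}
Let $N\geq3$ and $d\in\{2,3\}$. Take any masses $m_i>0$, any non-zero constants $k_{ij}$, and any $(h,c)$ satisfying (\ref{hyp}). Then $\Omega$ is a non-empty open invariant subset of the level $M$, and:
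\begin{enumerate}
\item For every solution in $\Omega$ and every $t_0\in\C$, the values of its branches at $t_0$ form a dense subset of $\Omega$.
\item Every measurable subset of $\C\times\Omega$ which is a union of graphs of solutions is null or has null complement. In particular, the same holds for every measurable subset of $\Omega$ which is a union of complex trajectories.
\end{enumerate}
\end{thm}

\begin{proof}
The manifold $Y$ is non-empty, and $(w,a)\mapsto(\frac12\langle v,v\rangle,a\wedge v)$ is a submersion at its points. By Lemma \ref{chazy}(1), $\Omega$ is a non-empty subset of $M$. A time shift by $s$ changes the data $(w,a)$ into $(w,a+sv)$, and so preserves $Y$. Hence every $(t_0,x_0)\in\C\times\Omega$ lies on the graph of a solution with data in $Y$. Following the flow along the corresponding path, we obtain a biholomorphism from an open subset of $Y$ onto a neighbourhood of $x_0$ in $M$. It sends $y$ to the value at $t_0$ of a branch of the solution with data $y$. In particular $\Omega$ is open.

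In the same way, if $y_1$ and $y_2$ are equivalent, there is a local biholomorphism of $Y$ that sends $y_1$ to $y_2$ and each nearby point to an equivalent point. The closure of a class is therefore a union of classes. By Proposition \ref{velocities}, it is $Y$. Assertion 1 follows by applying the charts just constructed.

Letting the time vary, these charts give coordinates $(t,y)$ on $\C\times\Omega$ in which the solutions are $y=\text{constant}$. A measurable union of graphs thus comes from a measurable union of classes in $Y$. By Proposition \ref{velocities}, its indicator function is constant almost everywhere. Countably many charts cover $\C\times\Omega$, and assertion 2 follows.
\end{proof}

\begin{rem}
Both restrictions are needed. For $N=2$ the Laplace-Runge-Lenz vector is an additional integral; in our argument, $\nabla U(w)$ is then parallel to $v$ and condition (b) fails. For $N=d=3$ and $c=0$, the velocities of a non-collinear configuration lie in its plane, so this plane is a first integral. The theorem with $d=2$ applies inside each non-degenerate plane.
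\end{rem}

\section{Application to integrability on a level}

\begin{lem}\label{Mconnected}
The level $M$ is connected.
\end{lem}

For the planar gravitational problem this is in \cite{MPC}. The general case is proved in the Appendix.

\begin{cor}\label{integrals}
Under the hypotheses of Theorem \ref{main}:
\begin{enumerate}
\item Every meromorphic first integral on $M$, and every time-dependent one on $\C\times M$, is constant. So is every first integral that is algebraic over the field of meromorphic functions on $\C\times M$.
\item A holomorphic function on $\C\times M$ that vanishes along one solution in $\Omega$ vanishes identically.
\end{enumerate}
\end{cor}

\begin{proof}
1. In a flow box, a meromorphic first integral $F$ does not depend on the flow coordinate. Choose a point of $\C\times\Omega$ at which $F$ is holomorphic. Then $F$ is holomorphic, with one and the same value, at all points of the graph through it. This graph is dense in the open set $\C\times\Omega$, so $F$ is constant by Lemma \ref{Mconnected}. If $F$ is only algebraic, differentiate its monic minimal equation along the flow. By minimality the coefficients are first integrals, hence constants.

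2. The function vanishes on the whole graph by analytic continuation, and we conclude in the same way.
\end{proof}

\begin{exmp}
{\em Take $d=2$, $k_{ij}=m_im_j$ and $(h,c)=(0,0)$. Integrability on this level, in the sense of \cite{MPC}, requires $2N-4$ independent rational first integrals on $M$. By Corollary \ref{integrals} there is not even one. The exception in the theorem of \cite{MPC} can therefore be removed, for all $N\geq3$ and all masses.}
\end{exmp}

\begin{exmp}
{\em Take $k_{ij}=-e_ie_j$ with non-zero charges. Theorem \ref{main} and Corollary \ref{integrals} apply to every classical atom, ion or molecule made of at least three point particles of finite mass, at every energy and every angular momentum allowed by (\ref{hyp}).}
\end{exmp}

\begin{rem}
Let the $k_{ij}$ and $c$ be real, and let $h>0$. The real limit velocities form a totally real submanifold of maximal dimension in $Q_h$, so almost all of them lie in $V$. The theorem therefore applies to the analytic continuation of every real hyperbolic motion whose limit velocity avoids a null set. Complex time is essential here: on the real hyperbolic motions, the limit velocity is itself a real-analytic first integral.
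\end{rem}

\section{Conclusion}

Along a free motion, the variational equation of the $N$-body problem has an explicit reduced form with an abelian Lie algebra. The monodromy at infinity turns this Lie algebra, and the branching of the reduction matrix, into limits of analytic continuations of true solutions. Hence on $\Omega$ the classical integrals are the only constraints on a solution, even among measurable ones.

We have not determined how large $\Omega$ is. If its complement in $M$ is a null set, the complex $N$-body problem is ergodic on the whole level. This would be a form of asymptotic completeness in complex time, and we leave it open. We also note that Corollary \ref{integrals} concerns functions defined on the whole level, whereas results such as \cite{Ts1,Ts2} exclude integrals defined only near a particular orbit.

\appendix
\section{Appendix: three algebraic lemmas}

\subsection{Proof of Lemma \ref{Vconnected}}

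Since $\dim E\geq4$, the quadric $\langle v,v\rangle=2h$ is irreducible, and it is smooth away from $0$. To prove that the coverings $Q_h$ and $Q$ are connected, it suffices to find, for each $\alpha$, a loop in the quadric that changes the sign of $\rho_\alpha$ only.

Take isotropic vectors $e_\pm\in\C^d$ with $2e_+\cdot e_-=1$. Put $v_i=x_ie_++y_ie_-$, where $\sum m_ix_i=\sum m_iy_i=0$. Then $v_\gamma^2=x_\gamma y_\gamma$ and $\langle v,v\rangle=\sum m_ix_iy_i$. As $N\geq3$, we can choose $x$ with $x_\alpha=0$, with $x_\gamma\neq0$ for $\gamma\neq\alpha$, and with all $x_i\neq0$. The linear form $y\mapsto\sum m_ix_iy_i$ is non-zero. It is not proportional to any $y\mapsto y_\gamma$, because the latter is represented in the mass metric by a vector with a zero coordinate. So we can choose $y$ with $\sum m_ix_iy_i=2h$ and all $y_\gamma\neq0$. Now move $x$ in a small complex disc on which $x_\alpha$ has a simple zero, and adjust $y$ holomorphically to stay on the quadric. The boundary of this disc is the required loop.

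Each condition of Definition \ref{generic} fails on an analytic subset of $Q_h$. We check that these subsets are proper.

For (a), take Jacobi vectors $\xi_1,\dots,\xi_{N-1}$, normalized by $\langle v,v\rangle=\sum\xi_j^2$, such that $\xi_1,\xi_2$ belong to the triangle containing $\alpha$ and $\gamma$. Let the first $\min(d,N-1)$ of them be non-zero multiples of distinct coordinate vectors, with $\sum\xi_j^2=2h$, and let the others be zero. Then the rank condition and the condition on $\alpha,\gamma$ hold. For (c), choose the coordinate plane suitably, which is possible since $c\neq0$. Each of these conditions thus holds on a non-empty Zariski open subset of the quadric.

For (b), it suffices to treat $b=\nabla U(w)$, for which
$$b_\alpha=-\sum_\gamma k_\gamma\mu_{\alpha\gamma}\,\rho_\gamma^{-3}\,v_\gamma .$$
Consider a sum $\sum_IC_I(v)\prod_{\gamma\in I}\rho_\gamma^{-3}$ over sets $I$ of pairs, with rational coefficients $C_I$. If it vanishes on $Q_h$, then applying all sign vectors shows that each $C_I$ vanishes there.

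Let $\gamma\neq\alpha$. In $\theta_\gamma-\theta_\alpha$, the coefficient of $\rho_\alpha^{-3}$ is
$$k_\alpha\,(\mu_{\alpha\alpha}v_\gamma-\mu_{\alpha\gamma}v_\alpha)\cdot v_\gamma\,/\,v_\gamma^2 .$$
The numerator is a non-zero quadratic form which vanishes at some non-zero real $v$ (take $v_\gamma=0$). So it is not divisible by $\langle v,v\rangle-2h$, and $\theta_\gamma\not\equiv\theta_\alpha$.

Let $\alpha,\gamma,\gamma'$ form a triangle. The components of $v_\gamma$ and $v_{\gamma'}$ orthogonal to $v_\alpha$ agree up to sign. In $\beta_\alpha^2$, the coefficient of $(\rho_\gamma\rho_{\gamma'})^{-3}$ is therefore
$$\pm2k_\gamma k_{\gamma'}\mu_{\alpha\gamma}\mu_{\alpha\gamma'}\big(v_\alpha^2v_\gamma^2-(v_\alpha\cdot v_\gamma)^2\big)/v_\alpha^2 .$$
It is non-zero where (a) holds, so $\beta_\alpha^2\not\equiv0$. \qed

\subsection{Proof of Lemma \ref{span}}

1. The map $a\mapsto a\wedge v$ is dual to the map $\xi\mapsto\xi v$ on $\so(d,\C)$. The latter is injective, because a skew matrix of rank at most one is zero. So the former is onto, and $W(w)$ is the orthogonal of $\so(d,\C)v$.

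Clearly $g_\alpha(w)\in W(w)$. It remains to show that a vector $u$ with $u_\alpha\cdot v_\alpha=0$ for all $\alpha$ lies in $\so(d,\C)v$. This is the classical infinitesimal rigidity of the complete graph. Put $x_i=v_i-v_1$ and $y_i=u_i-u_1$. Then $x_i\cdot y_j+x_j\cdot y_i=0$ for all $i,j$. Either $x_2,\dots,x_N$ are independent, or they span $\C^d$; in the second case these identities show that every linear relation between the $x_i$ holds between the $y_i$. So $x_i\mapsto y_i$ defines a linear map $\Pi(v)\to\C^d$. It is skew on the non-degenerate space $\Pi(v)$, and it extends to some $\xi\in\so(d,\C)$. All components of $u-\xi v\in E$ are equal, hence zero.

2. Let $E_\Pi=\{u\in E:u_i\in\Pi(v)\text{ for all }i\}$. This space is non-degenerate. The vectors $\iota_\alpha\beta_\alpha$ lie in $E_\Pi$ and are orthogonal to $v$. Taking $b=g_\gamma(w)$ with $\gamma$ adjacent to $\alpha$, we see that the $\beta_\alpha$ span the orthogonal of $v_\alpha$ in $\Pi(v)$. Suppose that $u\in E_\Pi$ is orthogonal to all $\iota_\alpha\beta_\alpha$. Then $u_\alpha=s_\alpha v_\alpha$ for some scalars $s_\alpha$. Two sides of any triangle are independent by (a), so the three scalars of a triangle coincide. Hence $u\in\C v$, which proves the claim. \qed

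\subsection{Proof of Lemma \ref{Mconnected}}

Put $n=\dim E$ and $\nu=d(d-1)/2$, so that $n-\nu\geq3$. The manifold $M$ has pure dimension $2n-\nu-1$. Let $W_q=\{u:q\wedge u=0\}$, the orthogonal of $\so(d,\C)q$. Let $Q^\circ\subset Q$ be the set where $\so(d,\C)q$ is non-degenerate of dimension $\nu$. It is Zariski open and contains the real non-collinear configurations, so it is connected.

Over $Q^\circ$, the equation $L=c$ reads $p=p_c(q)+u$, with a unique $p_c(q)\in\so(d,\C)q$ and any $u\in W_q$. The equation $H=h$ then prescribes $\langle u,u\rangle$. The part $M^\circ$ where $u\neq0$ consists of regular points. It maps onto $Q^\circ$ by a submersion whose fibres are connected, since $\dim W_q\geq3$. So $M^\circ$ is connected. It suffices to show that the rest of the level has dimension less than $2n-\nu-1$. There are three pieces.

The piece over $Q^\circ$ with $u=0$ has dimension at most $n$.

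Next, suppose that $(q,r)\notin Q^\circ$ and $\dim\Pi(q)\geq d-1$, so that $\dim W_q=n-\nu$. We claim that $W_q$ is not totally isotropic. This is clear if $n-\nu>n/2$. Otherwise $N=d=3$, and isotropy would give $q\in W_q=\so(3,\C)q$. Some $\xi\in\so(3,\C)$ would then be the identity on a plane, whereas its eigenvalues have the form $0,s,-s$. Thus $H=h$ is a non-trivial condition on $p$, and this piece has dimension at most $(n-1)+(n-\nu-1)$.

Finally, suppose that $d=3$ and $q$ is collinear. These configurations depend on $N+1$ parameters, and $\dim W_q=n-2>n/2$. This piece has dimension at most $(N+1)+(n-3)$, which is less than $2n-4$ because $n=3N-3$ and $N\geq3$. \qed

\end{document}
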